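\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{proposition}{section}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}

\begin{document}

\title[Spheres through a point in monotone manifolds]{Quantum periods, symplectic cohomology, and simply connected monotone manifolds which are not uniruled}
\author{Claude}
\date{Autonomous unpublished manuscript}

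\begin{abstract}
We prove that on every smooth Fano variety, quantum multiplication by $c_1$ has a positive real eigenvalue, namely the growth rate of the quantum period. This proves a conjecture of Galkin-Hu-Iritani-Ke-Li-Su. It implies that every monotone negative line bundle over a Fano variety has non-zero symplectic cohomology, which Ritter had shown for toric bases.

The proof uses the rational curves through a general point provided by Mori's theorem. We prove that Mori's theorem fails in symplectic topology, even in the simply connected case. In dimension $52$, and in all large even dimensions, we construct closed simply connected symplectic manifolds with $c_1=[\omega]$ for which every genus zero Gromov-Witten invariant with a point constraint vanishes in every non-zero class. Their Gromov width can be arbitrarily large.

The examples are monotone resolutions, by circle-actions, of twistor orbifolds of higher rank lattices. The main analytic ingredient is a no escape lemma for holomorphic spheres, based on a linear isoperimetric inequality.
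\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Non-vanishing results for monotone manifolds}
The goal of this paper is to find out how much the condition $c_1>0$ forces upon quantum cohomology when there is no torus action.

Let $B$ be a closed monotone symplectic manifold. Write $c_1(TB)=\lambda_B x$, where $x$ is a primitive integral class and $\lambda_B>0$. Let $E\to B$ be the line bundle with $c_1(E)=-kx$. For $1\leq k<\lambda_B$ its total space is monotone, and it is called a \emph{monotone negative line bundle}. Ritter \cite[Theorem 1]{Ritter1} proved that
\begin{equation}\label{EqRitter}
SH^*(E)\cong QH^*(E)/(\textrm{generalized }0\textrm{-eigenspace of }x*).
\end{equation}
So the symplectic cohomology, over which the wrapped Fukaya category is a module, is non-zero exactly when $x$ is not nilpotent in $QH^*(E)$. In \cite{Ritter2}, Ritter proved that it is non-zero for toric $B$, and left the general case open. The toric proof rests on Galkin's result \cite{Galkin} that the superpotential has a critical point with positive coordinates.

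In general there is no superpotential, but one still has the numbers which in the toric case are its periods:
$$
G_d=\sum_{c_1(\beta)=d}G_\beta,\qquad G_\beta=\int_{[\Mbar_{0,1}(B,\beta)]^{\mathrm{vir}}}\psi^{d-2}\,\ev^*[\pt]\qquad (d\geq 2),
$$
with $G_0=1$ and $G_1=0$. The series $\sum G_dt^d$ is the \emph{quantum period}. The substitute for Galkin's critical value is the \emph{A-model conifold value} of \cite{GHIKLS},
$$
T_B=\limsup_{d\to\infty}|d!\,G_d|^{1/d}.
$$
It measures the number of holomorphic spheres through a point. We will show that $T_B>0$ for all Fano varieties, whereas a simply connected monotone manifold need not have any sphere through a given point.
\\[1mm]
\emph{{\bf Convention.} Monotone means that $c_1$ is a positive multiple of $[\omega]$ in $H^2(\,\cdot\,;\R)$. A Fano variety is a smooth complex projective variety of positive dimension with ample anticanonical bundle. The ground field has characteristic zero, and eigenvalues are taken after setting the Novikov variable equal to $1$.}

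\subsection{Fano varieties and their negative line bundles}

\begin{theorem}\label{ThmFano}
Let $B$ be any Fano variety. Then $G_d\geq 0$ for all $d$, and $T_B$ is a strictly positive eigenvalue of quantum multiplication by $c_1(TB)$. In particular, $c_1(TB)\in QH^*(B)$ is not nilpotent.
\end{theorem}

\begin{corollary}\label{CorSH}
$SH^*(E)\neq 0$ for every monotone negative line bundle $E$ over a Fano variety.
\end{corollary}

That $T_B$ is an eigenvalue was conjectured by Galkin-Hu-Iritani-Ke-Li-Su \cite{GHIKLS}. They proved it when $B$ has a convenient Laurent polynomial mirror with non-negative coefficients. The inequality $T_B>0$ is anticipated in \cite{LuKeHu}, and non-nilpotence appears as a conjecture in \cite{JoKang}. The closest earlier work is by Mandel \cite{Mandel}. He observed that reducible curves do not contribute to $G_\beta$, and showed that $d!\,G_\beta$ counts curves if $B$ has a smooth anticanonical divisor. We need no such divisor: we identify $G_\beta$ with the degree of a weighted projective variety, and this yields an explicit lower bound.

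\subsection{Simply connected monotone manifolds which are not uniruled}
A closed symplectic manifold is \emph{uniruled} if some genus zero Gromov-Witten invariant $\langle \pt,a_2,\ldots,a_m\rangle_\beta$ with $\beta\neq 0$ is non-zero. Fano varieties are covered by rational curves, by Mori's theorem, so they are uniruled by Koll\'ar and Ruan \cite{Kollar2,Ruan}. Li-Ruan \cite[Sec.3.3]{LiRuan} asked whether every monotone manifold is uniruled (see also \cite[Sec.6.3]{FinePanov}). This holds in dimension $4$, where monotone manifolds are del Pezzo surfaces. It also holds in the presence of a Hamiltonian circle-action (McDuff \cite{McDuff}), and for the non-K\"ahler twistor spaces studied by Evans \cite{Evans}.

\begin{theorem}\label{ThmMain}
Let $q\geq 2$, $n=6q^2+q$ and $w>0$. There is a closed symplectic manifold $(X,\omega_X)$ of dimension $2n$ such that:
\begin{enumerate}
\item $X$ is simply connected;
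\item $c_1(TX)=[\omega_X]$;
\item there are an $\omega_X$-tame almost complex structure $J$ and a non-empty open set $U\subset X$ which meets no non-constant $J$-holomorphic sphere;
\item the Gromov width of $X$ is larger than $w$.
\end{enumerate}
Such manifolds also exist for every $n\geq 1400$.
\end{theorem}

The smallest examples have real dimension $52$. By (2) and (4) their Chern numbers $c_1^n$ are unbounded, so there are infinitely many deformation classes.

\begin{corollary}\label{CorGW}
For these $X$, every genus zero invariant in a non-zero class with a point constraint vanishes, with or without descendants. So $X$ is not uniruled, its quantum period is $1$, and $c_1(TX)*[\pt]=0$. The ring $QH^*(X)$ is not semisimple. The form $\omega_X$ is not K\"ahler, and no deformation of it admits a non-trivial Hamiltonian circle-action.
\end{corollary}

\noindent{\bf Remark.} \emph{The manifolds $X$ do contain $J$-holomorphic spheres away from $U$, and we do not claim that $c_1(TX)$ is nilpotent. So Ritter's question remains open for non-algebraic bases. Theorem \ref{ThmMain} shows that spheres through a point cannot prove non-nilpotence for all monotone manifolds.}

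\subsection{Outline of the construction}
We start from an elliptic adjoint orbit $Z$ of $G=Sp(2q,q)$, which fibres over the symmetric space $M$ of $G$. Symplectic twistor spaces of this kind go back to Reznikov \cite{Reznikov} and Fine-Panov \cite{FinePanov}. The first Chern class of our $Z$ was computed by Della Vedova-Gatti \cite{DellaVedovaGatti}. The idea of killing the fundamental group by resolving a twistor orbifold is due to Fine-Panov, who used crepant resolutions to obtain manifolds with $c_1=0$. In our setting there are four difficulties.

\begin{enumerate}
\item The fibres of $Z\to M$ are covered by spheres. We remove these from an open set by perturbing the Eells-Salamon structure \cite{EellsSalamon} along a gradient field (Section \ref{SecPerturb}). This is a non-linear version of Evans' use of vector fields to produce sections of obstruction bundles \cite{Evans}.
\item We need a lattice $\Gamma\subset G$ generated by its torsion, all of which is of one type and has widely separated fixed loci. This uses Margulis' normal subgroup theorem and Hilbert reciprocity (Appendix A).
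\item A monotone resolution of $\Gamma\backslash Z$ has exceptional divisors of a prescribed size, so a local normal form is not enough. We construct two global circle-actions on $Z$ and cut along them (Section \ref{SecConstruction}).
\item Spheres in the resolution no longer lift to $Z$, so the maximum principle on $M$ does not confine them. It is replaced by an isoperimetric inequality for planar curves (Section \ref{SecEscape}).
\end{enumerate}

Section \ref{SecFano} is independent of the later sections.

\section{The quantum period of a Fano variety}\label{SecFano}

\subsection{A lower bound for the coefficients}
The \emph{degree} of a curve in $B$ will mean its anticanonical degree. A non-constant map $u:\P^1\to B$ is \emph{free} if $u^*TB$ is globally generated. A free map has degree at least $2$, it satisfies $H^1(u^*TB(-1))=0$, and its multiple covers are free. The non-free curves of bounded degree lie in a proper closed subset, so by Mori's theorem free curves exist \cite[II.3, II.5]{Kollar1}. Fix $\kappa$ such that $-\kappa K_B$ is very ample.

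\begin{proposition}\label{PropBound}
Let $d=c_1(\beta)\geq 2$. If $\beta$ is the class of a free map then $G_\beta\geq(\kappa d)^{-d}$. Otherwise $G_\beta=0$.
\end{proposition}

\begin{proof}
Let $B_0\subsetneq B$ be a closed subvariety containing all non-free curves of degree at most $d$, and pick $y\notin B_0$. Embed $B\subset\P^N$ by $-\kappa K_B$ so that $y=[1:0:\cdots:0]$, and put $e=\kappa d$. The fibre $\mathcal{M}=\ev^{-1}(y)\subset\Mbar_{0,1}(B,\beta)$ has a virtual class of dimension $d-2$, over which $\psi^{d-2}$ integrates to $G_\beta$. The open substack $\mathcal{M}^\circ$ of maps with irreducible domain consists of free maps. So it is smooth of dimension $d-2$, and there the virtual class is the fundamental class. Deformations of a free map dominate $B$, so for general $y$ it is non-empty precisely when $\beta$ is the class of a free map.

{\bf Step 1}: a map to a weighted projective space. Let $V$ be the affine space of tuples of polynomials $(f_0,\ldots,f_N)$ in $w$ with
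$$
f_0=w^e+O(w^{e-2}),\qquad \deg f_i<e\quad (i\geq 1).
$$
Give the coefficients of $w^{e-j}$ weight $j$. All weights lie between $1$ and $e$.

Given a stable map $u$ in $\mathcal{M}$, let $C_0$ be the component containing the marked point. Choose a coordinate $w$ on $C_0$ for which that point is $\infty$. Write $u|_{C_0}=[g_0:\cdots:g_N]$ with coprime polynomials and $g_0$ monic. Let $w_1,\ldots,w_m$ be the nodes on $C_0$, and let $d_i\geq 1$ be the degree of the tree attached at $w_i$. Put $f_a=g_a\prod_i(w-w_i)^{\kappa d_i}$. After a unique translation of $w$, this tuple lies in $V$. It depends algebraically on $(u,w)$: this is Givental's morphism from stable maps into $\P^N\times\P^1$ of bidegree $(e,1)$ to the projective space of tuples of polynomials (\cite{Givental}, \cite[Lemma 2.6]{LLY}).

The tuple is never the origin $(w^e,0,\ldots,0)$, as then $C_0$ would be contracted and would have only two special points. The remaining freedom in $w$ is the choice of a non-zero tangent vector at the marked point. So we obtain a morphism
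$$
\Phi:\mathcal{M}\to[(V\setminus 0)/\C^*]\qquad\textrm{with}\qquad \psi=\Phi^*c_1(\mathcal{O}(1)).
$$

{\bf Step 2}: the image of $\mathcal{M}\setminus\mathcal{M}^\circ$ has dimension at most $d-3$. Fix $m\geq 1$ and the degrees $d_i$. The map $u|_{C_0}$ is constant or free, of degree $d_0=d-\sum d_i$, and sends $\infty$ to $y$. So it depends on $d_0$ parameters. If $d_i=1$, the tree at $w_i$ is a non-free curve, so $u(w_i)\in B_0$. Since $y\notin B_0$, this leaves finitely many choices for $w_i$. So in all cases $w_i$ contributes at most $d_i-1$ parameters, and the tuples depend on at most $d-m$ parameters. Translating and rescaling $w$ removes two of them. $\checkmark$

{\bf Step 3}. By Step 2, $\Phi_*[\mathcal{M}]^{\mathrm{vir}}$ is the push-forward of the closure of $\mathcal{M}^\circ$. The $\C^*$-bundle over $\mathcal{M}^\circ$ is a smooth scheme of parametrized maps, and it injects into $V$. So $G_\beta$ is a sum, over the components of $\mathcal{M}^\circ$, of the degrees of $(d-1)$-dimensional weighted cones in $V$.

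The degree of such a cone is $\lim_{s\to 1}(1-s)^{d-1}H(s)$, where $H$ is the Hilbert series of its coordinate ring. Some $d-1$ of the coordinates of $V$, of weights $j_1,\ldots,j_{d-1}$ say, are algebraically independent on the cone. Thus $H(s)\geq\prod(1-s^{j_i})^{-1}$ for $0<s<1$, and the degree is at least $1/\prod j_i\geq e^{-d}$.
\end{proof}

\subsection{The conifold value is an eigenvalue}
The remaining step is a standard Laplace transform argument (compare \cite{GHIKLS}).

\begin{proof}[{\bf Proof of Theorem \ref{ThmFano}}]
By Proposition \ref{PropBound}, all $G_d\geq 0$. Applying it to the multiple covers of one free curve, $d!\,G_d\geq d!\,(\kappa d)^{-d}\geq(3\kappa)^{-d}$ for infinitely many $d$. So $T_B>0$.

Write $(\cdot,\cdot)$ for the Poincar\'e pairing on $H^{\mathrm{even}}(B)$, and let $C=c_1(TB)*$. Let $N$ act on $H^{2j}(B)$ by $\dim_\C B-j$. Define $s_0=[\pt]$, and define $s_m$ for $m\geq 1$ by
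$$(s_m,a)=\sum_{\beta\neq 0}\langle\psi^{m-1}\pt,a\rangle_\beta.$$
For $a\in H^{2j}(B)$, only classes with $c_1(\beta)=m+j$ contribute. The string equation gives $(s_m,1)=G_m$. Since $c_1\cup[\pt]=0$, the divisor equation and the topological recursion relation give
$$
(m+N)s_m=Cs_{m-1}\qquad(m\geq 1),\qquad Ns_0=0.
$$
So $Y(\tau)=\sum m!\,s_m\tau^m$ converges near $0$, and in particular $T_B<\infty$. It satisfies
$$
\tau(1-\tau C)\,Y'=(\tau C-N)\,Y.
$$
Hence $Y$ continues analytically along any path which avoids $0$ and the reciprocals of the eigenvalues of $C$.

The series $(Y,1)=\sum d!\,G_d\tau^d$ has non-negative coefficients and radius of convergence $1/T_B$. By Pringsheim's theorem it is singular at $1/T_B$. If $T_B$ were not an eigenvalue, we could continue $Y$ along a path inside the disc of convergence to a neighbourhood of $1/T_B$, a contradiction.
\end{proof}

\subsection{The symplectic cohomology of negative line bundles}

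\begin{proof}[{\bf Proof of Corollary \ref{CorSH}}]
By \eqref{EqRitter}, we must show that $x*$ is not nilpotent on $QH^*(E)$. The bundle $E$ is holomorphic and all compact curves lie in the zero section. So the evaluation maps are proper, and we may use algebraic Gromov-Witten invariants (apply \cite{LiTian} to the compactification $\P(E\oplus\mathcal{O})$). Put $\lambda_E=\lambda_B-k>0$. Define operators on $H^{\mathrm{even}}(E)$ by $U_0=\mathrm{id}$ and
$$
U_m(a)=\sum_{x(\beta)=m}(\ev_1)_*\Big(\frac{\ev_2^*a}{1-\psi_1}\cap[\Mbar_{0,2}(E,\beta)]^{\mathrm{vir}}\Big).
$$
Then $U(t)=\sum U_mt^m$ satisfies the quantum differential equation
$$t\partial_t(t^xU)=t^xU\circ(x*_t),$$
so it is an entire function. The $U_m(1)$ are the coefficients of the small $J$-function of $E$, at $z=1$. Let $J_m$ be the corresponding coefficients for $B$. The quantum Lefschetz theorem for the inverse Euler class (\cite{CoatesGivental}, \cite[Sec.4]{CCIT}) gives
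\begin{equation}\label{EqLefschetz}
U_m(1)=J_m\cdot\prod_{j=0}^{km-1}(-kx-j).
\end{equation}
There is no mirror map. Indeed, after restoring $z$, the right-hand side is homogeneous of degree $-\lambda_Em$ and divisible by $x$, so it is $O(z^{-2})$.

The $H^0$-component of $J_m$ is $G_{\lambda_Bm}$. So by \eqref{EqLefschetz}, the $H^2$-component of $U_m(1)$ is $\pm\frac{(km)!}{m}G_{\lambda_Bm}\,x$. As $(\lambda_Em)!\,(km)!\geq 2^{-\lambda_Bm}(\lambda_Bm)!$, Theorem \ref{ThmFano} implies
\begin{equation}\label{EqGrowth}
\limsup_{m\to\infty}\big((\lambda_Em)!\,\|U_m\|\big)^{1/m}\geq(T_B/2)^{\lambda_B}>0.
\end{equation}

Let $A=x*_1$, let $D$ act on $H^{2j}$ by $j$, and put $t=\tau^{\lambda_E}$. The grading gives $x*_t=\tau^{1-D}A\tau^D$. So $Y=t^xU\tau^{-D}$ solves $Y'=Y(\lambda_EA-D/\tau)$. If $A$ were nilpotent, it would have arbitrarily small operator norm for suitable norms on $H^{\mathrm{even}}(E)$. By Gronwall's inequality, $U(\tau^{\lambda_E})$ would then have exponential type zero. By the Cauchy estimates, this contradicts \eqref{EqGrowth}.
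\end{proof}

\section{The twistor space of $Sp(2q,q)$}

\subsection{The symplectic form and the first Chern class}\label{SecTwistor}
From now on, $q\geq 2$ and
$$\boxed{p=2q.}$$
Write $\HH=\C\oplus\C\jj$ for the quaternions. Let $\HH^{p,q}$ be the right $\HH$-module of columns, with the standard Hermitian form of signature $(p,q)$. Let $G=Sp(p,q)$ be its isometry group, and let $b(\xi,\eta)=\mathrm{Re}\,\mathrm{tr}(\xi\eta)$ on the Lie algebra $\mathfrak{g}$. The Cartan decomposition is
$$
\mathfrak{g}=\mathfrak{k}\oplus\mathfrak{p},\qquad \mathfrak{k}=\mathfrak{sp}(p)\oplus\mathfrak{sp}(q),\qquad \mathfrak{p}=\left\{\left(\begin{smallmatrix}0&x\\x^*&0\end{smallmatrix}\right):x\in\HH^{p\times q}\right\}.
$$
The symmetric space $M$ of $G$ is the set of positive $p$-dimensional subspaces $P\subset\HH^{p,q}$. It carries the non-positively curved metric induced by $b|_{\mathfrak{p}}$.

Let $Z\subset\mathfrak{g}$ be the adjoint orbit of $z_0=\mathrm{diag}(i\cdot 1_p,0_q)$. So $Z=G/L$, where $L=U(p)\times Sp(q)$. Its points are the $z\in\mathfrak{g}$ which square to $-1$ on some $P\in M$ and vanish on $P^\perp$. The map
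$$\pi:Z\to M,\qquad z\mapsto P$$
has fibre $Sp(p)/U(p)$, so $Z$ is simply connected. The tangent space at $z_0$ is identified with $\mathfrak{p}\oplus\mathfrak{m}$, where $\mathfrak{m}\subset\mathfrak{sp}(p)$ consists of the matrices $S\jj$ with $S$ complex and symmetric. So $\dim_\R Z=2n$, where
$$n=2pq+\tfrac12p(p+1)=6q^2+q.$$

The operator $\ad\,z_0$ acts on $\mathfrak{p}$ by $x\mapsto ix$, and on $\mathfrak{m}$ by $y\mapsto 2iy$. So each $z\in Z$ determines an orthogonal complex structure $j=\ad\,z$ on $T_{\pi(z)}M$. This embeds $Z$ as a parallel subbundle of $\mathrm{End}(TM)$. We write tangent vectors to $Z$ as pairs $(v,a)$, where $v\in TM$ and $a$ is the covariant derivative of $j$. Thus $a$ is skew-symmetric and $aj=-ja$. At $z_0$, the possible $a$ are the left multiplications by elements of $\mathfrak{m}$. The Eells-Salamon almost complex structure and the Kirillov-Kostant-Souriau form are
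$$
J_0(v,a)=(jv,-ja),\qquad\omega([\xi,z],[\eta,z])=b(z,[\xi,\eta]).
$$
On $\mathfrak{p}\oplus\mathfrak{m}$ we have $J_0(x,y)=(ix,-iy)$. Since $b$ is positive on $\mathfrak{p}$ and negative on $\mathfrak{k}$, $J_0$ is $\omega$-compatible. With the convention $\omega(\cdot,X_H)=dH$, the element $\xi\in\mathfrak{g}$ has Hamiltonian $H_\xi(z)=-b(z,\xi)$.

\begin{lemma}[see \cite{DellaVedovaGatti}]\label{LemChern}
The bundle $\det_\C TZ$ has a $G$-invariant connection whose Chern form is $\omega/2\pi$.
\end{lemma}
\begin{proof}
The bundle is associated to a character $\chi$ of $L$. With respect to $J_0$, the element $z_0$ acts with weight $1$ on $\mathfrak{p}$ and weight $-2$ on $\mathfrak{m}$. The total weight is $2pq-p(p+1)=-p=b(z_0,z_0)$. Since $z_0$ spans the centre of the Lie algebra of $L$, we get $d\chi=i\,b(z_0,\cdot)$. So the canonical invariant connection has curvature $F(\xi,\eta)=-i\,b(z_0,[\xi,\eta])$, and $iF/2\pi=\omega/2\pi$.
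\end{proof}

\subsection{Plurisubharmonic functions}
For a function $f$ on an open subset of $M$, let $\alpha_f=-d(f\circ\pi)\circ J_0$. So $\alpha_f(v,a)=\langle j\nabla f,v\rangle$. Differentiating, and writing $H$ for the Hessian of $f$,
\begin{equation}\label{Eqdalpha}
d\alpha_f((v,a),(v',a'))=\langle a\nabla f+jHv,v'\rangle-\langle a'\nabla f+jHv',v\rangle.
\end{equation}
For $(v',a')=J_0(v,a)$ the terms involving $a$ cancel, so the Levi form is
$$
\boxed{d\alpha_f((v,a),J_0(v,a))=L_f(v):=\langle Hv,v\rangle+\langle Hjv,jv\rangle.}
$$
Let $M'\subset M$ be the totally geodesic submanifold of those $P$ which lie in the hyperplane $\HH^{p,q-1}$ where the last coordinate vanishes.

\begin{lemma}\label{LemPsh}\strut
\begin{enumerate}
\item There are $c>0$ and a smooth $f:M\to\R$ with $|\nabla f|=1$ and $L_f(v)\geq c|v|^2$ on all of $Z$.
\item Let $\rho$ be the distance from a point or from $M'$. Then $L_{\log\rho}\geq 0$ wherever $\rho>0$.
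\end{enumerate}
\end{lemma}
\begin{proof}
Along a geodesic with unit tangent $\mathbf{n}\in\mathfrak{p}$, the Jacobi equation in a parallel frame is $Y''=A^2Y$. Here $A\geq 0$ is the constant operator with $A^2=(\ad\,\mathbf{n})^2|_{\mathfrak{p}}$.

(1) Let $f$ be the Busemann function of a regular geodesic ray (see \cite{Eberlein}). At every point, $\mathbf{n}=\nabla f$ is conjugate to one fixed regular vector, and $H=A$. The kernel of $A$ is the centralizer of $\mathbf{n}$ in $\mathfrak{p}$, which is abelian. For $v\neq 0$ it cannot contain both $v$ and $jv$, because $b(z,[v,jv])=|v|^2$. So $L_f(v)>0$. Modulo $G$, the triples $(z,\mathbf{n},v)$ with $|v|=1$ form a compact set, which gives $c$.

(2) Transport the splitting $TM=TM'\oplus\nu$ in parallel along the geodesics normal to $M'$. In the case of a point, take $\nu=TM$. Over $M'$, this is the eigenspace splitting for $\mathrm{diag}(1,\ldots,1,-1)$, which commutes with $A$ and with every $j$. So $A$ and $j$ preserve the splitting everywhere. By the Jacobi equation, the Hessian of $\rho^2/2$ is $\rho A\tanh(\rho A)\geq 0$ on $TM'$, and $\rho A\coth(\rho A)\geq 1$ on $\nu$. As $\nabla\rho$ and $j\nabla\rho$ are orthonormal vectors in $\nu$,
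$$
\rho^2L_{\log\rho}(v)=L_{\rho^2/2}(v)-2\,d\rho(v)^2-2\,d\rho(jv)^2\geq 2|v_\nu|^2-2|v_\nu|^2=0.\qedhere
$$
\end{proof}

\subsection{A local perturbation of the almost complex structure}\label{SecPerturb}

\begin{lemma}\label{LemPerturb}
Let $o\in M$. There is an $\omega$-tame $J$ on $Z$ which equals $J_0$ outside the preimage of the unit ball around $o$, and there is a non-empty open subset $U$ of that preimage which meets no non-constant $J$-holomorphic sphere in $Z$.
\end{lemma}
\begin{proof}
Let $f=\tfrac12\mathrm{dist}(o,\cdot)^2$, so $H\geq 1$. Let $s\geq 0$ be a function on $M$, compactly supported in the open unit ball, with $s(o)>0$. Define
$$
J(v,a)=(jv+s\,a\nabla f,\,-ja).
$$
Then $J^2=-1$, and $J$ is tame if $s$ is small. Since $a$ is skew-symmetric, $-d(f\circ\pi)\circ J$ is still $\alpha_f$. By \eqref{Eqdalpha}, for small $s$,
\begin{align*}
d\alpha_f((v,a),J(v,a))&=L_f(v)+s|a\nabla f|^2+s\langle(jH+Hj)v,a\nabla f\rangle\\
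&\geq|v|^2+\tfrac{s}{2}|a\nabla f|^2.
\end{align*}
Let $U$ be the open set where $s>0$ and $a\mapsto a\nabla f$ is injective. For a $J$-holomorphic sphere $u$, the form $u^*d\alpha_f$ is non-negative and exact, so it vanishes. Hence $du=0$ on $u^{-1}(U)$. So $u$ is constant if it meets $U$.

It remains to show that $U\neq\emptyset$. Since $p=2q$, there is an arbitrarily small $x=x_1+x_2\jj\in\mathfrak{p}$ for which the complex $p\times 2q$ matrix $(x_1|x_2)$ is invertible. Then $S\jj x=S\overline{x}_1\jj-S\overline{x}_2$ vanishes only for $S=0$. After acting by $G$, we may assume that $o$ is reached from $\pi(z_0)$ by the geodesic with initial velocity $-x$. Then $\nabla f=x$ at $\pi(z_0)$, so $z_0\in U$.
\end{proof}

\subsection{Large balls}

\begin{lemma}\label{LemBalls}
$(Z,\omega)$ contains symplectic balls of every size.
\end{lemma}
\begin{proof}
Writing $\HH^{p,q}=(\R^{2,1})^{\oplus q}\otimes\HH$ embeds $SO_0(2,1)$ in $G$. The generator $z_1$ of the rotations of the positive plane lies in $Z$. In $\mathfrak{so}(2,1)$ there are conjugates $y_\epsilon$ of $\epsilon z_1$ which converge to a nilpotent $y_0\neq 0$ as $\epsilon\to 0$. The irreducible representations of $SO_0(2,1)$ have odd dimension, and on each of them both $z_1$ and $y_0$ have one-dimensional kernel. So the $G$-orbit of $y_0$ has dimension $2n$.

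Fix a small ball around $0$ in a complement to $\ker\ad\,y_0$. On this ball, the maps $\xi\mapsto\Ad(e^\xi)y_\epsilon\in\epsilon Z$ converge smoothly to a chart for the orbit of $y_0$. The pull-backs of the symplectic forms of the orbits converge as well. So by Moser's argument, $(Z,\epsilon\omega)$ contains a ball whose size is independent of small $\epsilon$.
\end{proof}

\section{Circle-actions and the construction of $X$}\label{SecConstruction}

\subsection{Lattices generated by reflections}\label{SecLattice}
Let $\zeta=e^{2\pi i/3}$ and $\sigma=\mathrm{diag}(1,\ldots,1,\zeta)\in G$. We call the $G$-conjugates of $\sigma$ \emph{reflections}, and their fixed sets in $M$ \emph{mirrors}. The inverse of a reflection is a reflection. The mirror of $\sigma$ is $M'$, and its centralizer is $G_\sigma=Sp(p,q-1)\times U(1)$. Since $\sigma$ rotates every normal vector of $M'$ by the angle $2\pi/3$, non-positive curvature implies
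\begin{equation}\label{EqDisplace}
\mathrm{dist}(P,\sigma P)\geq\sqrt3\,\mathrm{dist}(P,M').
\end{equation}
In Appendix A we prove:

\begin{proposition}\label{PropLattice}
For every $R>0$ there is a cocompact lattice $\Gamma\subset G$ containing $\sigma$, with a normal subgroup $\Gamma_0$ of index $3$, such that:
\begin{enumerate}
\item every element of $\Gamma_0\setminus\{1\}$ moves every point of $M$ by more than $12R$;
\item every element of order $3$ in $\Gamma$ is a reflection;
\item $\Gamma$ is generated by reflections.
\end{enumerate}
\end{proposition}

From now on, mirrors are those of reflections in $\Gamma$. Proposition \ref{PropLattice} has two consequences.
\begin{itemize}
\item[(a)] If $\gamma\in\Gamma\setminus\{1\}$ moves some point by at most $4R$, then $\gamma$ is a reflection. Indeed $\gamma^3\in\Gamma_0$ moves that point by at most $12R$.
\item[(b)] Each mirror belongs to exactly one reflection in $\sigma\Gamma_0$, and distinct mirrors are more than $6R$ apart. Indeed, if the mirrors of $\gamma,\gamma'\in\sigma\Gamma_0$ are within $6R$, then $\gamma^{-1}\gamma'\in\Gamma_0$ moves a point by at most $12R$.
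\end{itemize}
By (b), the stabilizer of a mirror in $\Gamma$ centralizes its reflection. By (a), $\Gamma\backslash Z$ is a closed symplectic orbifold which is singular exactly over the mirrors.

\subsection{Two circle-actions}
Let $Z'=\pi^{-1}(M')$, which is the fixed set of $\sigma$ in $Z$. The moment map for $Sp(p,q-1)$ sends $z$ to its upper left block $z'\in\mathfrak{sp}(p,q-1)$. Deleting the last coordinate maps $P=\pi(z)$ isomorphically onto some $P'\in M'$. Call this map $\Pi:P\to P'$. Then $z'=\Pi z\Pi^*$ on $P'$, and $z'$ vanishes on the orthogonal complement of $P'$. The eigenvalues of $\Pi^*\Pi$ are $1,\ldots,1,\cosh^2\ell$, where $\sqrt2\,\ell=\mathrm{dist}(P,P')$.

So on $P'$ there is a polar decomposition $z'=I\,|z'|$, with $|z'|\geq 1$ and $I=I(z)\in Z'$. Define
$$
H_1(z)=\mathrm{Re}\,\mathrm{tr}\,|z'|-p,\qquad H_2=H_\xi\quad\textrm{for }\xi=\mathrm{diag}(0,\ldots,0,i).
$$
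Both functions are $G_\sigma$-invariant. The first is an instance of Thimm's method \cite{GuilleminSternberg}, here applied to a non-compact group.

\begin{lemma}\label{LemTorus}
The map $\mu=(\mu_1,\mu_2)=\tfrac12(H_1-H_2,\,H_1+H_2)$ generates an action of $\T=\T_1\times\T_2=\R^2/2\pi\Z^2$ on $Z$ which commutes with $G_\sigma$ and preserves $P'$. Moreover:
\begin{enumerate}
\item the sublevel sets of $H_1=\mu_1+\mu_2$ lie over bounded neighbourhoods of $M'$;
\item $\T$ fixes $Z'$, and acts on the normal space $\C^p\oplus\C^p$ with weights $(1,0)$ and $(0,1)$;
\item $\sigma$ acts as the element $2\pi(\tfrac23,\tfrac13)\in\T$;
\item $\mu_i\geq 0$, $\mu^{-1}(0)=Z'$, and the stabilizer of $z$ is the product of those $\T_i$ for which $\mu_i(z)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Any $\eta\in\mathfrak{sp}(p,q-1)$ near $z'$ has a spectral subspace near $P'$. The trace of $|\eta|$ on that subspace is a smooth function of $\eta$, whose differential at $z'$ is $-b(I,\cdot)$. So $X_{H_1}(z)=[I(z),z]$. As $I$ commutes with $z'$, the flow preserves $z'$, and it is
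$$z\mapsto\Ad(e^{tI(z)})z.$$
This is $2\pi$-periodic. It commutes with the flow $\Ad(e^{\theta\xi})$ of $H_2$, which also preserves $z'$. The element $e^{\pi I}e^{\pi\xi}$ is $-1$ on the sum of $P'$ and the last coordinate line. This sum contains $P$, so $(t,\theta)=(\pi,\pi)$ acts trivially. We obtain an action of $\T$ with angle coordinates $(t-\theta,t+\theta)$ and moment map $\mu$. Claim (3) follows from $\sigma=e^{2\pi\xi/3}$.

The eigenvalues of $|z'|$ have product $\cosh^2\ell$, so $H_1\geq p(\cosh^{2/p}\ell-1)$. This proves (1), and shows that $H_1$ vanishes exactly on $Z'$. A critical point of $H_1$ is fixed by $e^{\pi I}$. That element is $-1$ on $P'$, and $+1$ on the negative definite space $P'^\perp$. So $P=P'$, and the critical set of $H_1$ is $Z'$.

The normal space of $Z'$ at $z_0$ is given by the last column $x\in\HH^p$ of $\mathfrak{p}$. The map $z\mapsto z'$ is $\sigma$-invariant, so its derivative vanishes in these directions. Hence the linearized action is $x\mapsto e^{it}xe^{-i\theta}$. Writing $x=x_1+x_2\jj$ gives (2).

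By (1), the sublevel sets of $H_1$ are compact modulo $G_\sigma$. So the downward gradient flow of $H_1$, for a $G_\sigma\times\T$-invariant metric, carries each point equivariantly into a neighbourhood of $Z'$ where the action is linear. Hence the only stabilizers are $1$, $\T_1$, $\T_2$ and $\T$. Since $d\mu_i=0$ along the fixed set of $\T_i$, the flow also shows that $\mu_i=0$ there. On a level set $H_1=c>0$, the extrema of $\mu_1$ occur at points whose stabilizer has positive dimension. So $0\leq\mu_1\leq c$, that is $\mu_1,\mu_2\geq 0$. Finally, a zero of $\mu_i$ is a minimum, so it is fixed by $\T_i$.
\end{proof}

\subsection{The symplectic cut}\label{SecCut}
Put
$$\boxed{\varepsilon=p-1.}$$
Fix $r\geq 2$, depending only on $q$, such that $\{H_1\leq 5\varepsilon\}$ lies over the $(r-1)$-neighbourhood of $M'$. Take $R>r+2$, and let $\Gamma$ be as in Proposition \ref{PropLattice}. Transport $\mu$ to the $r$-neighbourhood of each mirror, using any element of $G$ which conjugates $\sigma$ to the reflection in $\sigma\Gamma_0$ with that mirror. By (b) and $G_\sigma$-invariance, the result is well-defined and $\Gamma$-invariant.

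Let $Z^{\mathrm{reg}}$ be the smooth part of $\Gamma\backslash Z$. The torus $\T'=\T/\langle\sigma\rangle$ acts on the region $0<H_1<5\varepsilon$ of $Z^{\mathrm{reg}}$. Its stabilizers are the images of those in Lemma \ref{LemTorus}(4), because $\T$ preserves $P'$ whereas $\Gamma_0$ acts freely on $M$. Its lattice of circle subgroups is $\Z^2+\Z u_1$, where we put
$$u_1=(\tfrac23,\tfrac13),\qquad u_2=(\tfrac13,\tfrac23).$$

For $0<\tau\leq\varepsilon$, let $X_\tau$ be the symplectic cut \cite{LMTW} of $Z^{\mathrm{reg}}$ along
$$\langle\mu,u_1\rangle\geq\tau,\qquad\langle\mu,u_2\rangle\geq\tau.$$
So we discard the points violating one of these inequalities, and we collapse the circle generated by $u_i$ where $\langle\mu,u_i\rangle=\tau$. The new moment polygon has vertices $(0,3\tau)$, $(\tau,\tau)$, $(3\tau,0)$, and inward normals
$$(1,0),\quad u_1,\quad u_2,\quad(0,1).$$
Any two consecutive normals form a basis of the lattice. So the collapsed tori act freely, and $X_\tau$ is a closed symplectic manifold. We continue to call its symplectic form $\omega$, and we define
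$$(X,\omega_X)=(X_\varepsilon,\ \omega/2\pi).$$

By Lemma \ref{LemTorus} and the local normal form for torus actions, near each point there is a vector field $W$ with $d\mu(W)=\mu$. These patch together by a partition of unity. The flow of $W$, which we call the \emph{dilation}, identifies each level set of $\mu$ with one close to the singular locus. Near a component of that locus, the level sets are bundles over it with fibre $S^{2p-1}/\Z_3$ or $(S^{2p-1})^2/\Z_3$, so they are connected.

Thus each component of the singular locus is replaced by two connected symplectic divisors $D_1,D_2$. The complement $X^\circ\subset X$ of all these divisors is an open subset of $Z^{\mathrm{reg}}$.

\subsection{Monotonicity}

\begin{lemma}\label{LemMonotone}
$c_1(TX)=[\omega_X]$.
\end{lemma}
\begin{proof}
By Lemma \ref{LemChern}, $\delta=c_1(TX)-[\omega_X]$ vanishes on $X^\circ$. So $\delta$ is a real linear combination of the Poincar\'e duals of the new divisors. Fix one pair $D_1,D_2$, and let $\delta_1,\delta_2$ be their coefficients.

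First let $\tau$ be small, and use an equivariant Darboux chart $\C^{2p}\times\C^{n-2p}$ at a point of $Z'$. It shows that $X_\tau$ contains, with trivial normal bundle, a neighbourhood of the compact divisors of the toric manifold obtained by cutting $\C^{2p}/\Z_3$. The fan of that toric manifold has the $2p$ standard edges $e_{i,a}$, where $i=1,2$ and $1\leq a\leq p$. It has two more edges, corresponding to $D_1$ and $D_2$:
$$
f_1=\tfrac13\sum_a(2e_{1,a}+e_{2,a}),\qquad f_2=\tfrac13\sum_a(e_{1,a}+2e_{2,a}).
$$
The relations
$$\sum_ae_{1,a}-2f_1+f_2=0,\qquad\sum_ae_{2,a}+f_1-2f_2=0$$
define classes $\beta_1,\beta_2\in H_2$, whose intersection numbers with the toric divisors are the coefficients in the relations. On the toric manifold, $c_1$ is dual to the sum of all toric divisors, and $[\omega]/2\pi$ is dual to $-\tau(D_1+D_2)$ (see \cite[Sec.3.1]{Ritter2}). Hence
\begin{equation}\label{EqAreas}
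c_1(TX_\tau)(\beta_i)=p-1,\qquad\omega(\beta_i)=2\pi\tau.
\end{equation}

The $X_\tau$ form a smooth family. Near the divisors, they are the reductions of one Hamiltonian torus action at the levels $(\tau,\tau)$, on which that torus acts freely. So $c_1(\beta_i)$ is constant, and $\omega(\beta_i)$ is an affine function of $\tau$ by Duistermaat-Heckman \cite{DH}. Thus \eqref{EqAreas} holds up to $\tau=\varepsilon=p-1$, where it says $\delta(\beta_i)=0$. So $-2\delta_1+\delta_2=\delta_1-2\delta_2=0$, and $\delta_1=\delta_2=0$.
\end{proof}

\subsection{The fundamental group}

\begin{lemma}\label{LemPi1}
$X$ is simply connected.
\end{lemma}
\begin{proof}
The dilation retracts both $X^\circ$ and $Z^{\m{reg}}$ onto the complement of $\{H_1<4\varepsilon\}$. The preimage of $Z^{\mathrm{reg}}$ in $Z$ is the complement of submanifolds of codimension $4p$, so it is simply connected, and $\Gamma$ acts freely on it. Thus $\pi_1(X^\circ)=\Gamma$, and this surjects onto $\pi_1(X)$.

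A meridian of $D_1$ is an orbit of the circle generated by $u_1$. By Lemma \ref{LemTorus}(3), it lifts to a path from $z$ to $\gamma z$, where $\gamma$ is the reflection in the corresponding mirror. The meridian bounds a disc in $X$. So all reflections die in $\pi_1(X)$, and they generate $\Gamma$.
\end{proof}

\section{A no escape lemma for spheres}\label{SecEscape}

\subsection{The almost complex structure}
Pick $o\in M$ at distance $2R$ from $M'$. By (b), it is at distance at least $2R$ from all mirrors. By (a) and \eqref{EqDisplace}, every non-trivial element of $\Gamma$ moves $o$ by more than $2R$.

Let $\rho$ be the distance from the union of the orbit $\Gamma o$ and the mirrors. The components of that union are at least $2R$ apart. So $\rho$ is smooth where $0<\rho<R$, and there Lemma \ref{LemPsh}(2) applies. The following regions of $\Gamma\backslash Z$ are not affected by the cut, so we regard them as subsets of $X$:
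\begin{itemize}
\item the region $\{\rho\geq r\}$;
\item the preimage of the open $R$-ball around $o$, which is a copy of an open subset of $Z$.
\end{itemize}
Let $J$ be a tame almost complex structure on $X$ which equals $J_0$ on the first region, and which equals the structure of Lemma \ref{LemPerturb} on the second. Near the divisors it is arbitrary. We extend $\max(\rho,r)$ continuously to $X$ by the value $r$.

\subsection{An isoperimetric inequality}
Let $u$ be a $J_0$-holomorphic curve, and let $v=\pi\circ u$. In a holomorphic coordinate $x+iy$ we have $v_y=jv_x$. So $v$ is weakly conformal, and its area and length elements are $dA=|v_x|^2\,dx\,dy$ and $ds=|v_x|\,|dx+i\,dy|$. Moreover,
$$u^*d\alpha_f=L_f(v_x)\,dx\,dy.$$

\begin{lemma}\label{LemIso}
There is a constant $C$, depending only on $q$, with the following property. If $\Omega\subset\P^1$ is a compact subsurface with smooth (possibly empty) boundary, and $u:\Omega\to\{\rho>r\}\subset X$ is $J$-holomorphic, then
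$$\int_\Omega dA\leq C\int_{\partial\Omega}ds.$$
\end{lemma}
\begin{proof}
We may assume that $\Omega$ is connected. Let $f$ and $c$ be as in Lemma \ref{LemPsh}(1). Suppose that $u$ lifts to a map $\widetilde{u}:\widetilde{\Omega}\to Z$ on some covering of $\Omega$, and let $\eta\geq 0$ be a smooth compactly supported function on $\widetilde{\Omega}$. By Stokes' theorem and $|\nabla f|=1$,
$$
c\int\eta^2dA\leq\int\eta^2\,\widetilde{u}^*d\alpha_f\leq\int_{\partial\widetilde{\Omega}}\eta^2ds+2\int\eta\,|\nabla\eta|\,|v_x|\,dx\,dy.
$$
Therefore
\begin{equation}\label{EqCutoff}
\frac{c}{2}\int_{\widetilde{\Omega}}\eta^2dA\leq\int_{\partial\widetilde{\Omega}}\eta^2ds+\frac{2}{c}\int_{\widetilde{\Omega}}|\nabla\eta|^2dx\,dy.
\end{equation}
The last integral is conformally invariant.

Call a boundary circle \emph{short} if its length is less than $1$. By (a) and \eqref{EqDisplace}, no non-trivial element of $\Gamma$ moves a point of $\{\rho>r\}$ by less than $1$. So short circles have trivial monodromy in $\Gamma$. Let $m$ be the number of the remaining circles, so $m\leq\int_{\partial\Omega}ds$. If $m=0$ then $u$ itself lifts, and the claim follows by taking $\eta=1$.

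Suppose $m\geq 1$. Each boundary circle bounds a disc in $\P^1\setminus\Omega$. Remove three points from each of the $m$ discs whose boundary is not short. The resulting surface $\Sigma\supset\Omega$ has a complete hyperbolic metric of area $2\pi(3m-2)$. The kernel of $\pi_1(\Omega)\to\pi_1(\Sigma)$ is normally generated by short circles. So $u$ lifts on each component of the preimage $\widetilde{\Omega}$ of $\Omega$ in the universal cover $\mathbb{D}$ of $\Sigma$.

For $y\in\mathbb{D}$, let $\eta_y$ be a fixed bump function of the hyperbolic distance from $y$, normalized so that $\eta_y^2$ has hyperbolic integral $1$. Its Dirichlet energy $c_0$ does not depend on $y$. Apply \eqref{EqCutoff} to $\eta_y$, and integrate over $y$ in a fundamental domain for $\Sigma$ with respect to hyperbolic area. Unfolding the integrals gives
$$
\frac{c}{2}\int_\Omega dA\leq\int_{\partial\Omega}ds+\frac{2c_0}{c}\cdot 2\pi(3m-2)\leq\Big(1+\frac{12\pi c_0}{c}\Big)\int_{\partial\Omega}ds.\qedhere
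$$
\end{proof}

\subsection{The no escape lemma}

\begin{lemma}[No escape lemma]\label{LemEscape}
Suppose $R^2>(r+2)^2+8C^2(r+2)$. Then a $J$-holomorphic sphere in $X$ which meets $\{\rho>r+1\}$ is contained in a fibre of $\pi$.
\end{lemma}
\begin{proof}
Let $u$ be the sphere, and put $\varrho=\max(\rho,r)\circ u$. For regular values $t\in(r,R)$ of $\varrho$, define the flux
$$
\Phi(t)=\int_{\partial\{\varrho\leq t\}}u^*\alpha_{\log\rho}=\frac1t\int_{\partial\{\varrho\leq t\}}*\,d\varrho\ \geq\ 0.
$$
By Stokes' theorem and Lemma \ref{LemPsh}(2), $\Phi$ is non-decreasing. By the coarea formula,
\begin{equation}\label{EqCoarea}
\int_{t_1<\varrho<t_2}|\nabla\varrho|^2dx\,dy=\int_{t_1}^{t_2}t\,\Phi(t)\,dt.
\end{equation}
Let $\Phi_0$ be the supremum of $\Phi$ on $(r,r+2)$. Let $\chi(t)$ be the function which is $0$ for $t\leq r+1$, is $1$ for $t\geq r+2$, and is linear in between. Put
$$\mathcal{A}=\int_{\P^1}\chi(\varrho)^2dA.$$

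Apply Lemma \ref{LemIso} to $\Omega=\{\varrho\geq t\}$, multiply by $(\chi^2)'(t)$, and integrate in $t$. By the coarea formula and Cauchy-Schwarz,
$$
\mathcal{A}\leq 2C\int\chi(\varrho)\chi'(\varrho)\,|\nabla\varrho|\,|v_x|\,dx\,dy\leq 2C\mathcal{A}^{1/2}\Big(\int_{r+1<\varrho<r+2}|\nabla\varrho|^2dx\,dy\Big)^{1/2}.
$$
So by \eqref{EqCoarea}, $\mathcal{A}\leq 4C^2(r+2)\,\Phi_0$.

On the other hand, $|\nabla\varrho|\leq|v_x|$, since $v$ is weakly conformal and $\rho$ is $1$-Lipschitz. So
$$
\mathcal{A}\geq\int_{r+2}^Rt\,\Phi(t)\,dt\geq\tfrac12\big(R^2-(r+2)^2\big)\,\Phi_0.
$$
By the assumption on $R$, the two bounds force $\Phi_0=0$, and thus $\mathcal{A}=0$. So $v$ is locally constant on the non-empty open set $\{\varrho>r+1\}$. A component of that set is then also closed, so it is all of $\P^1$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[{\bf Proof of Theorem \ref{ThmMain}}]
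The constants $r$ and $C$ depend only on $q$, so we may take $R$ as large as Lemma \ref{LemEscape} requires. Claims (1) and (2) are Lemmas \ref{LemPi1} and \ref{LemMonotone}.

Let $U$ be the open set over the unit ball around $o$ given by Lemma \ref{LemPerturb}. By Lemma \ref{LemEscape}, a $J$-holomorphic sphere through $U$ avoids $\{\rho>r+1\}$. Being connected, it stays over the closed $(r+1)$-ball around $o$. So it is a sphere in $Z$, and it is constant by Lemma \ref{LemPerturb}. This proves (3).

By Lemma \ref{LemBalls}, $(Z,\omega/2\pi)$ contains a compact ball of capacity larger than $w$. For large $R$, a $G$-translate of it lies over the $R$-ball around $o$, and thus in $X$. This proves (4).

Properties (1)-(4) pass to products, using the product of the almost complex structures and of the sets $U$. The values $q=2,3$ give $n=26,57$. Every integer $n\geq 25\cdot 56=1400$ is a non-negative integer combination of these.
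\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{CorGW}}]
No non-constant genus zero $J$-holomorphic stable map passes through a point of $U$. So the constrained moduli spaces are empty, and the invariants vanish. Thus $a*[\pt]=a\cup[\pt]$ for all $a$. In particular $[\pt]$ is a non-zero nilpotent element, so $QH^*(X)$ is not semisimple. A monotone K\"ahler manifold is a Fano variety, so it is uniruled. Finally, Gromov-Witten invariants are deformation invariant, and a closed manifold with a non-trivial Hamiltonian circle-action is uniruled \cite{McDuff}.
\end{proof}

\section{Appendix A: Construction of the lattice}

The natural candidate is a deep congruence subgroup, extended by $\sigma$. The issue is that an element of order $3$ which is congruent to $\sigma$ might rotate a positive quaternionic line instead of a negative one. Such an element would act non-trivially on the fibres of $\pi$ over its fixed set, and Section \ref{SecConstruction} would not apply. Hilbert reciprocity rules this out.

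\begin{proof}[{\bf Proof of Proposition \ref{PropLattice}}]
{\bf Step 1}: the congruence subgroup. Let $F=\Q(\sqrt2)$, $F'=F(\zeta)$, $\mathcal{O}'=\Z[\sqrt2,\zeta]$, and $\mathcal{O}=\mathcal{O}'\oplus\mathcal{O}'\jj\subset\HH$. After rescaling the last $q$ coordinates, $G$ is the isometry group of
$$
Q(x,y)=\sum_{a\leq p}\overline{x}_ay_a-\sqrt2\sum_{a>p}\overline{x}_ay_a.
$$
At the other real place of $F$ this form is positive definite. So the matrices in $G$ with entries in $\mathcal{O}$ form a cocompact lattice $\Gamma(1)$ \cite{BorelHC}, which contains $\sigma$. Let $\Gamma(N)$ be its principal congruence subgroup of level $N=6^k$.

By cocompactness, only finitely many conjugacy classes in $\Gamma(1)$ contain an element which moves some point by at most $12R$. The groups $\Gamma(6^k)$ are normal and nested, with trivial intersection. So for large $k$, $\Gamma(N)$ has property (1). In particular it is torsion-free, and it has index $3$ in $\Gamma_1=\Gamma(N)\langle\sigma\rangle$.

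{\bf Step 2}: for large $k$, every $\gamma\in\sigma\Gamma(N)$ with $\gamma^3=1$ is a reflection.

Regard $\mathcal{O}^{p+q}$ as a right $\mathcal{O}'$-module. The $F'$-component of $Q$ is a Hermitian form on it, which is unimodular at all finite places not dividing $2$. The operator
$$\Pi_\gamma(x)=\tfrac13\big(x+\gamma x\zeta^{-1}+\gamma^2x\zeta^{-2}\big)$$
is the orthogonal projection to the $\zeta$-eigenspace of $\gamma$ over $F'$. Its trace is an integer between $0$ and $2(p+q)$, and $3\Pi_\gamma\equiv 3\Pi_\sigma$ modulo $N$. So for large $k$ the trace is $1$.

Let $e$ be the last basis vector, and let $y=\Pi_\gamma(e)$. Then $3y\equiv 3e$ modulo $N$. So $y$ spans the $\zeta$-eigenspace, and $y\jj$ spans the $\zeta^{-1}$-eigenspace. Thus $\gamma y=y\zeta$, and $\gamma$ is the identity on $(y\HH)^\perp$. It remains to show that $Q(y,y)<0$. Equivalently, we need the positivity of
$$\delta=Q(y,y)/Q(e,e)\in F^\times.$$
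We check that $\delta$ is a local norm from $F'$ at every other place of $F$.
\begin{itemize}
\item At the places dividing $6$, $\delta$ is close to $1$ for large $k$, uniformly in $\gamma$. So it is a square.
\item At any other finite place, $\Pi_\gamma$ is an integral orthogonal projection of a unimodular lattice. So its image is unimodular of rank one, and $\delta$ is a unit times a norm. As $F'/F$ is unramified there, units are norms.
\item At the second real place, $Q$ is definite, so $\delta$ is positive.
\end{itemize}
By Hilbert reciprocity, $\delta$ is also a norm at the remaining real place. So $\delta>0$. $\checkmark$

{\bf Step 3}. Every element of order $3$ in $\Gamma_1$ lies in $\sigma^{\pm1}\Gamma(N)$, so it is a reflection by Step 2. Let $\Gamma\subset\Gamma_1$ be the subgroup generated by the reflections in $\Gamma_1$. It is normal and not central. The group $G$ is simple with finite centre, and has real rank $q\geq 2$. By Margulis' theorem \cite[Chp.IV]{Margulis}, a non-central normal subgroup of a lattice in such a group has finite index. So $\Gamma$ is a cocompact lattice, and we take $\Gamma_0=\Gamma\cap\Gamma(N)$.
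\end{proof}

\begin{thebibliography}{99}
\bibitem{BorelHC} A. Borel and Harish-Chandra, \emph{Arithmetic subgroups of algebraic groups}, Ann. of Math. 75 (1962).
\bibitem{CCIT} T. Coates, A. Corti, H. Iritani and H.-H. Tseng, \emph{Computing genus-zero twisted Gromov-Witten invariants}, Duke Math. J. 147 (2009).
\bibitem{CoatesGivental} T. Coates and A. Givental, \emph{Quantum Riemann-Roch, Lefschetz and Serre}, Ann. of Math. 165 (2007).
\bibitem{DellaVedovaGatti} A. Della Vedova and A. Gatti, \emph{Almost K\"ahler geometry of adjoint orbits of semisimple Lie groups}, arXiv:1811.06958.
\bibitem{DH} J. J. Duistermaat and G. J. Heckman, \emph{On the variation in the cohomology of the symplectic form of the reduced phase space}, Invent. Math. 69 (1982).
\bibitem{Eberlein} P. Eberlein, \emph{Geometry of nonpositively curved manifolds}, University of Chicago Press, 1996.
\bibitem{EellsSalamon} J. Eells and S. Salamon, \emph{Twistorial construction of harmonic maps of surfaces into four-manifolds}, Ann. Scuola Norm. Sup. Pisa 12 (1985).
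\bibitem{Evans} J. D. Evans, \emph{Quantum cohomology of twistor spaces and their Lagrangian submanifolds}, arXiv:1106.3959.
\bibitem{FinePanov} J. Fine and D. Panov, \emph{Hyperbolic geometry and non-K\"ahler manifolds with trivial canonical bundle}, Geom. Topol. 14 (2010).
\bibitem{Galkin} S. Galkin, \emph{The conifold point}, arXiv:1404.7388.
\bibitem{GHIKLS} S. Galkin, J. Hu, H. Iritani, H.-Z. Ke, C. Li and Z. Su, \emph{Revisiting Gamma conjecture I: counterexamples and modifications}, arXiv:2405.16979.
\bibitem{Givental} A. Givental, \emph{Equivariant Gromov-Witten invariants}, Internat. Math. Res. Notices (1996), no. 13.
\bibitem{GuilleminSternberg} V. Guillemin and S. Sternberg, \emph{The Gelfand-Cetlin system and quantization of the complex flag manifolds}, J. Funct. Anal. 52 (1983).
\bibitem{JoKang} H. Jo and J. Kang, \emph{Biran decomposition and relative symplectic cohomology}, arXiv:2610.01334.
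\bibitem{Kollar1} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem{Kollar2} J. Koll\'ar, \emph{Low degree polynomial equations: arithmetic, geometry and topology}, European Congress of Mathematics, Vol. I, Birkh\"auser, 1998.
\bibitem{LMTW} E. Lerman, E. Meinrenken, S. Tolman and C. Woodward, \emph{Nonabelian convexity by symplectic cuts}, Topology 37 (1998).
\bibitem{LiTian} J. Li and G. Tian, \emph{Comparison of algebraic and symplectic Gromov-Witten invariants}, Asian J. Math. 3 (1999).
\bibitem{LiRuan} T.-J. Li and Y. Ruan, \emph{Symplectic birational geometry}, arXiv:0906.3265.
\bibitem{LLY} B. Lian, K. Liu and S.-T. Yau, \emph{Mirror principle I}, Asian J. Math. 1 (1997).
\bibitem{LuKeHu} J. Lu, H.-Z. Ke and J. Hu, \emph{Exponential concentration for quantum periods via mirror symmetry}, arXiv:2605.16051.
\bibitem{Mandel} T. Mandel, \emph{Fano mirror periods from the Frobenius structure conjecture}, arXiv:1903.12014.
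\bibitem{Margulis} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.
\bibitem{McDuff} D. McDuff, \emph{Hamiltonian $S^1$-manifolds are uniruled}, Duke Math. J. 146 (2009).
\bibitem{Reznikov} A. Reznikov, \emph{Symplectic twistor spaces}, Ann. Global Anal. Geom. 11 (1993).
\bibitem{Ritter1} A. F. Ritter, \emph{Floer theory for negative line bundles via Gromov-Witten invariants}, arXiv:1106.3975.
\bibitem{Ritter2} A. F. Ritter, \emph{Circle-actions, quantum cohomology, and the Fukaya category of Fano toric varieties}, arXiv:1406.7174.
\bibitem{Ruan} Y. Ruan, \emph{Virtual neighborhoods and pseudo-holomorphic curves}, Turkish J. Math. 23 (1999).
\end{thebibliography}

\end{document}
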